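\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\U}{\mathrm U}
\newcommand{\e}{\varepsilon}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\err}{err}

\title[Fast scrambling of random quantum circuits]{Fast scrambling of random quantum circuits: strong unitary designs via kinetic constraints}
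\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Random quantum circuits are random walks on the unitary group of $n$ qubits which serve as the basic stochastic models of chaotic quantum dynamics. With all-to-all interactions they are expected to scramble in a time of order $\log n$. A demanding form of this prediction asks that the circuit be a \emph{strong unitary design}: no algorithm making $k$ adaptive queries to the circuit, its inverse, its transpose or its conjugate should distinguish it from a Haar unitary with advantage $\e$. So far this was achieved only by circuits assembled from blocks for that purpose, while for the original models the known bound was linear in $n$. In this paper we prove that a time $O(k\log^2(2k)\log(nk/\e))$ suffices for the all-to-all models, and a time $O(n^{1/d}+k\log^3(nk/\e))$ for nearest neighbour gates in a $d$-dimensional box. Both bounds have the optimal order in $n$. The proof treats the circuit as a kinetically constrained model, and combines the persistence of infections with a restricted entropy inequality and a general passage from parallel to adaptive queries.
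\end{abstract}
\maketitle

\section{Introduction}
\subsection{State of the art and two conjectures}
A random quantum circuit on $n$ qubits is a random walk on the unitary group $\U(2^n)$. Pairs of qubits are picked at random, either among all pairs or among the edges of a lattice, and an independent Haar distributed element of $\U(4)$, called a \emph{gate}, is applied to each of them. Time is normalised so that a qubit meets a number of gates of order one per unit time. Hayden and Preskill \cite{HP} and Sekino and Susskind \cite{SS} used the all-to-all version as a toy model of a black hole, and it lies behind the prediction that such systems scramble information in a time of order $\log n$.

To make the prediction precise one compares the circuit $U$ with a Haar unitary through experiments which use it a bounded number of times. The experiments that probe scrambling, such as the measurement of out-of-time-order correlations, use $U^{-1}$ or $\bar U$ together with $U$. This led Schuster, Ma, Lombardi, Brand\~ao and Huang \cite{SMLBH} to call a random unitary a \emph{strong $\e$-approximate $k$-design} if it passes, up to an error $\e$, every test making $k$ adaptive queries to $U,U^{-1},U^T,\bar U$ (see Definition \ref{def:strong}). In this language fast scrambling takes the following form.

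\begin{conjecture}\label{conj:1}
For fixed $k$ and $\e$, the all-to-all random circuit is a strong $\e$-approximate $k$-design after a time $O(\log n)$.
\end{conjecture}

On a lattice an inverse query detects the light cone, and one expects this to be the only obstruction.

\begin{conjecture}\label{conj:2}
For fixed $k,\e$ and $d$, the nearest neighbour random circuit in a $d$-dimensional box with $n$ sites is a strong $\e$-approximate $k$-design after a time $O(n^{1/d})$.
\end{conjecture}

It is known that \emph{some} circuits attain these depths. In \cite{SMLBH} strong designs are built in logarithmic depth with auxiliary qubits, and in polylogarithmic depth from Haar gates arranged in blocks. Parella-Dilm\'e, Barber\`a-Rodr\'iguez, Oliviero and Mele \cite{PBOM} reach logarithmic depth without auxiliary qubits. Folkertsma, Grevink, Helsen and Dutkiewicz \cite{FGHD} reach depth $O(n^{1/d}+k\log^7k\,\log(nk/\e))$ on grids, for $\e$ not too small. All these constructions glue together designs on small blocks, during whose preparation the gates joining different blocks are switched off.

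Much less is known about the circuits of the two conjectures. Second moments reduce to a classical Markov chain, which has been studied in detail \cite{HL,BF}. For general $k$, to our knowledge, the only available route goes through the spectral gap \cite{BHH,CHHLMT}. Baer and Haah \cite{BH} recently proved that the gap is bounded below uniformly in $n$ and $k$, which yields a time $O(nk+\log(1/\e))$. Results for forward queries alone, such as \cite{SHH,LL} for block circuits and the polylogarithmic bound of \cite{LaR} for parallel queries to unstructured circuits, do not give strong designs. Indeed they hold on the line, where a strong design needs a time of order $n$.

The difficulty is a degeneracy familiar from kinetically constrained models. Let $U\otimes\bar U$ act on two copies of the system. Call a site \emph{healthy} if its two qubits are in the Bell state $\Omega=(|00\rangle+|11\rangle)/\sqrt2$, and \emph{infected} if they are in a state orthogonal to $\Omega$. A gate does nothing to two healthy sites. The infections therefore evolve as a one facilitated model, similar to the biased annihilating branching process, and the configurations with a single infection force the logarithmic Sobolev constant to be at least of order $n$.

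Martinelli, Shapira and Toninelli \cite[Section 4]{MST}, building on \cite{BCRT}, get around the same obstruction for their $\delta$-West process. They first show, by a separate argument, that infections persist in every long interval. They then show that on such configurations a much better logarithmic Sobolev inequality holds, because each block can be refreshed with the help of an infection lying to its left. The aim of this paper is to carry this idea over to quantum circuits and to prove both conjectures, with a nearly linear dependence on $k$ (Theorem \ref{thm:main}).

In the rest of this section we fix the notation and define the models. Section \ref{sec:general} contains a general result which reduces adaptive queries to parallel ones. In Section \ref{sec:main} we state the main theorem and derive it from two inputs, the persistence of infections and a restricted entropy inequality. These are proved in Sections \ref{sec:pers} and \ref{sec:ent}.

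\subsection{Notation}
The qubits are indexed by a set $\Lambda$ of $n\ge2$ \emph{sites}, and $\pi$ is the Haar measure on $\U(2^n)$. Representations are unitary and finite dimensional, and $K$ always denotes a finite dimensional Hilbert space. The letters $c,C$ stand for positive constants which may change from line to line. They are universal, except that for the lattice circuit they may depend on $d$.

We write $\|\cdot\|_1,\|\cdot\|_2,\|\cdot\|$ for the trace, Hilbert--Schmidt and operator norms, and $\tau_X$ for the maximally mixed state on a space $X$. For positive operators with the same trace, $D(\rho\|\sigma)=\tr\rho(\log\rho-\log\sigma)$. We recall from \cite{Wat} that $D$ is nonnegative, jointly convex and non-increasing under quantum channels, and that
\begin{equation}\label{eq:cond}
D(\rho_{XY}\|\tau_X\otimes\rho_Y)\le 2\log(\dim X)\,\tr\rho .
\end{equation}
A \emph{twirl} is a map $E(\rho)=\int g\rho g^*\,dg$, the integral being over a compact group of unitaries. Since $\log E\sigma$ commutes with the group, $D(\rho\|E\rho)=\tr\rho\log\rho-\tr E\rho\log E\rho$ and
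\begin{equation}\label{eq:pyth}
D(\rho\|E\sigma)=D(\rho\|E\rho)+D(E\rho\|E\sigma).
\end{equation}

Let $Q(U)=1\oplus U\oplus\bar U$, a representation of $\U(2^n)$ on $\bbC^3\otimes\bbC^{2^n}$. A \emph{$k$-query algorithm} is a map
\[
f(U)=Y_k\,Q(U)^{\pm1}\,Y_{k-1}\cdots Y_1\,Q(U)^{\pm1}f_0 ,
\]
where $f_0$ is a unit vector in a space $\bbC^3\otimes\bbC^{2^n}\otimes K'$, the $Y_j$ are fixed unitaries on that space, and the signs are arbitrary. This covers adaptive queries to $U,U^{-1},U^T,\bar U$ and to their controlled versions.

\begin{definition}\label{def:strong}
A probability measure $\nu$ on $\U(2^n)$ is a \emph{strong $\e$-approximate $k$-design} if, for every $k$-query algorithm $f$,
\[
\Big\|\int\kb{f(U)}{f(U)}\,(\nu-\pi)(dU)\Big\|_1\le\e .
\]
\end{definition}
This is the notion of measurable error of \cite{SMLBH}, with controlled queries allowed.

\subsection{The three circuits}
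Each circuit is a product of i.i.d.\ \emph{steps}, and $\nu_m$ is its law after $m$ steps. Note that $\nu_m$ is invariant under $U\mapsto U^{-1}$. To each model we attach the number $\kappa$ of steps in a unit of time and a scale $R$.

\subsubsection{The parallel circuit}
Here $n$ is even. A step applies independent gates to the pairs of a uniformly random perfect matching of $\Lambda$. We set $\kappa=1$ and $R=\log n$.

\subsubsection{The sequential circuit}
A step applies one gate to a uniformly random pair of sites. We set $\kappa=n$ and $R=\log n$. This circuit and the previous one are the \emph{all-to-all} circuits.

\subsubsection{The lattice circuit}
Here $\Lambda=\{1,\dots,\ell\}^d$, and a step applies one gate to a uniformly random nearest neighbour edge. We set $\kappa=n$ and $R=\ell=n^{1/d}$.

\subsection{The spectral gap}
Fix a representation $V$ of $\U(2^n)$. Let $P=\int V\,d\pi$, and let $P_e$ be the average of $V$ over a gate on the pair $e$. These are orthogonal projections. Given an ordering $x_1,\dots,x_n$ of $\Lambda$, let $P_{\rm odd}$ and $P_{\rm even}$ be the products of the $P_{\{x_i,x_{i+1}\}}$ over odd and over even $i<n$.

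\begin{theorem}[Baer and Haah \cite{BH}]\label{thm:BH}
There is a universal $\gamma>0$ such that $\|P_{\rm even}P_{\rm odd}-P\|\le1-\gamma$ for all $n\ge2$ and all $V$.
\end{theorem}

The result is stated in \cite{BH} for $\mathrm{SU}(2^n)$. To pass to $\U(2^n)$ take $V$ irreducible. If the scalar matrices act nontrivially then $P_{\rm odd}=P=0$. Otherwise all the averages coincide with those over the special unitary groups.

\begin{corollary}\label{cor:gap}
For the three circuits and all $V$, $\|\int V\,d\nu_m-P\|\le e^{-cm/\kappa}$.
\end{corollary}
\begin{proof}
If $v$ is a unit vector with $Pv=0$, then
\[
\gamma\le\|v-P_{\rm even}P_{\rm odd}v\|\le\|(1-P_{\rm even})v\|+\|(1-P_{\rm odd})v\|.
\]
Since the projections within a layer commute, we get
\[
\tfrac12\gamma^2(1-P)\le(1-P_{\rm odd})+(1-P_{\rm even})\le\sum_{i<n}(1-P_{\{x_i,x_{i+1}\}}).
\]
For the lattice circuit we order $\Lambda$ along a Hamiltonian path. For the all-to-all circuits we average over all orderings; in the parallel case we use the first inequality and the fact that each layer is contained in a uniform perfect matching. In all cases $1-\int V\,d\nu_1\ge(c/\kappa)(1-P)$. This is enough because $\int V\,d\nu_1$, an average of projections, is positive.
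\end{proof}

\section{A general result on adaptive queries}\label{sec:general}
In this section $\nu$ is an arbitrary probability measure on $\U(2^n)$. Let $\cP\subset L^2(\pi)$ be the space of polynomials of total degree at most $k$ in the entries of $U$ and $\bar U$. It is finite dimensional, and it is invariant under left and right translations and under $U\mapsto U^{-1}$. A representation has \emph{degree at most $k$} if its matrix entries belong to $\cP$.

\begin{definition}
The \emph{parallel error} of $\nu$ is
\[
\delta_k(\nu)=\sup_{V,\xi}\Big\|\int V(U)\kb{\xi}{\xi}V(U)^*\,(\nu-\pi)(dU)\Big\|_1 ,
\]
where $V$ has degree at most $k$ and $\xi$ is a unit vector in the space of $V$.
\end{definition}

As $V$ may be replaced by $V\otimes1_K$, inputs entangled with a reference system are included.

\begin{theorem}\label{thm:comp}
Let $\nu,\nu'$ be invariant under $U\mapsto U^{-1}$, with $\delta_k(\nu),\delta_k(\nu')\le\delta$. If $g\sim\nu$ and $h\sim\nu'$ are independent, then the law of $hg$ is a strong $24k\sqrt\delta$-approximate $k$-design.
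\end{theorem}

This is a quantum counterpart of a theorem of Maurer and Pietrzak \cite{MP} on random permutations. As in \cite{MH}, we keep the randomness of the oracle in a purifying register and compare two purifications one query at a time. The comparison map is provided by the next lemma, a form of the continuity of Stinespring dilations \cite{KSW}.

We view $f\in\cP\otimes K$ as a $K$-valued function, and we set $\hat f(h,g)=f(hg)$, so that $\hat f\in\cP\otimes\cP\otimes K$. A subscript $g$ or $h$ on an operator indicates the variable on which it acts.

\begin{lemma}\label{lem:T}
If $\delta_k(\nu)\le\delta$, there is a linear contraction $T:\cP\to L^2(\nu)$ such that, for every $K$ and every $f\in\cP\otimes K$,
\begin{equation}\label{eq:T}
\|T_g\hat f-\hat f\|_{L^2(\pi\otimes\nu)}\le\sqrt\delta\,\|f\|_{L^2(\pi)} .
\end{equation}
\end{lemma}

\subsection{Proof of Lemma \ref{lem:T}}
Let $V$ be the representation by right translations on $\cP\otimes K$. It has degree at most $k$, and $\hat f(\cdot,g)=V(g)f$. Let $\|f\|_{L^2(\pi)}=1$. When the variable $g$ has law $\pi$, the vector $\hat f$ is a purification of $\int V\kb ffV^*\,d\pi$. When it has law $\nu$, it is a purification of $\int V\kb ffV^*\,d\nu$.

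Let $T$ range over the contractions from $\cP$ to the image of $\cP$ in $L^2(\nu)$, and set
\[
\varphi(T,f)=\operatorname{Re}\,\langle\hat f,T_g\hat f\rangle_{L^2(\pi\otimes\nu)} .
\]
By Uhlmann's theorem, $\max_T\varphi(T,f)$ is the fidelity $\|\sqrt{\rho}\sqrt{\sigma}\|_1$ of the two states $\rho,\sigma$ above. By the Fuchs--van de Graaf inequality it is at least $1-\delta/2$ (see \cite{Wat} for both facts).

Now $\varphi$ is linear in $T$. It depends on $f$ only through the reduced density matrix of $f$ on $\cP$, and it does so linearly. Both variables range over compact convex sets. The minimax theorem thus gives a single $T$ with $\varphi(T,f)\ge1-\delta/2$ for all $K$ and all unit $f$. For this $T$ the square of the left-hand side of \eqref{eq:T} is at most $2-2\varphi(T,f)\le\delta$. \qed

\subsection{Proof of Theorem \ref{thm:comp}}
Let $T$ be given by the lemma for $\nu$. Apply the lemma also to $\nu'$, and conjugate the resulting contraction by the map $f(U)\mapsto f(U^{-1})$, which is unitary on $\cP$ and on $L^2(\nu')$. We obtain a contraction $T':\cP\to L^2(\nu')$ such that
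\begin{equation}\label{eq:T'}
\|T'_h\hat f-\hat f\|_{L^2(\nu'\otimes\pi)}\le\sqrt\delta\,\|f\|_{L^2(\pi)} .
\end{equation}
Let $K$ be the space on which the algorithm acts. For $F\in\cP\otimes\cP\otimes K$ we put
\[
\err(F)=\|T'_hT_gF-F\|_{L^2(\nu'\otimes\nu)} .
\]

\begin{claim}
If $f,f'\in\cP\otimes K$ have norm one and $f'(U)=Q(U)f(U)$, then $|\err(\hat f)-\err(\hat f')|\le4\sqrt\delta$.
\end{claim}
\begin{proof}[Proof of the claim]
Since $Q$ is a representation, the state halfway through the query has two expressions,
\[
F(h,g):=Q(g)\hat f(h,g)=Q(h)^{-1}\hat f'(h,g).
\]
The first has degree at most $k$ in $h$ and the second has degree at most $k$ in $g$, so $F\in\cP\otimes\cP\otimes K$. As $T_g$ commutes with multiplication by $Q(h)^{-1}$,
\[
T_gF-Q(g)T_g\hat f=Q(h)^{-1}(T_g\hat f'-\hat f')-Q(g)(T_g\hat f-\hat f).
\]
By \eqref{eq:T} this has norm at most $2\sqrt\delta$ in $L^2(\pi\otimes\nu)$. The left-hand side lies in $\cP\otimes L^2(\nu)\otimes K$. We apply to it the contraction $T'_h$, which commutes with multiplication by $Q(g)$, and get
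\[
\|T'_hT_gF-Q(g)T'_hT_g\hat f\|_{L^2(\nu'\otimes\nu)}\le2\sqrt\delta .
\]
Because $F=Q(g)\hat f$ and $Q(g)$ is unitary, it follows that $|\err(F)-\err(\hat f)|\le2\sqrt\delta$. In the same way, the identity
\[
T'_hF-Q(h)^{-1}T'_h\hat f'=Q(g)(T'_h\hat f-\hat f)-Q(h)^{-1}(T'_h\hat f'-\hat f')
\]
and \eqref{eq:T'} give $|\err(F)-\err(\hat f')|\le2\sqrt\delta$.
\end{proof}

All the intermediate states of a $k$-query algorithm $f$ are unit vectors of $\cP\otimes K$. The initial one is constant. Since \eqref{eq:T} and \eqref{eq:T'} show that $T1$ and $T'1$ are within $\sqrt\delta$ of $1$, we have $\err(\hat f_0)\le2\sqrt\delta$. The unitaries $Y_j$ do not change the error. By the claim each query adds at most $4\sqrt\delta$; for an inverse query one exchanges $f$ and $f'$. Hence $\err(\hat f)\le6k\sqrt\delta$.

For any orthogonal projection $\Pi$ on $K$ we conclude that
\[
\|\Pi\hat f\|_{L^2(\nu'\otimes\nu)}\le\|T'_hT_g\Pi\hat f\|_{L^2(\nu'\otimes\nu)}+6k\sqrt\delta\le\|\Pi f\|_{L^2(\pi)}+6k\sqrt\delta .
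\]
The squares of the two outer norms are the probabilities of the outcome $\Pi$ for $hg$ and for a Haar unitary. The first exceeds the second by at most $12k\sqrt\delta$, and the trace norm is twice the largest such difference. \qed

\section{Results for the three circuits}\label{sec:main}
Our main result proves Conjectures \ref{conj:1} and \ref{conj:2}.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $k\ge1$ and $\e\in(0,1/2]$. Then $\nu_m$ is a strong $\e$-approximate $k$-design in each of the following cases:
\begin{enumerate}[(a)]
\item for the parallel circuit, if $m\ge Ck\log^2(2k)\log(nk/\e)$;
\item for the sequential circuit, if $m\ge Cnk\log^2(2k)\log(nk/\e)$;
\item for the lattice circuit, if $m\ge Cn\big(n^{1/d}+k\log^3(nk/\e)\big)$.
\end{enumerate}
\end{theorem}

\begin{remark}
For fixed $k\ge2$ these bounds have the right order in $n$, by the usual light cone argument. With one query to $U$ and one to $\bar U$ one can sample the infected set $\eta_m$ of Section \ref{sec:pers} started from a single infection. For a Haar unitary its mean size is at least $3n/4$. At time $t=m/\kappa$ the mean size is at most $e^{2t}$ for the all-to-all circuits, and at most $C(1+t)^d$ on the lattice.

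Moreover $\bbP(|\eta_m|=1)\ge e^{-Ct}$, against $3n/(4^n-1)$ for a Haar unitary. Thus the term $\log(1/\e)$ in (a) and (b) is also needed when $n$ is large and $\e\ge2^{-n}$. The same example shows that no \emph{relative} error bound for these tests can hold before a time of order $n$.
\end{remark}

From now on we fix an integer $L\ge20\log(2nk)$, and we set
\begin{equation}\label{eq:Gamma}
\Gamma=\begin{cases}C_0\,\kappa k\log^2(2k)&\text{for the all-to-all circuits,}\\ C_0\,\kappa kL^2&\text{for the lattice circuit,}\end{cases}
\end{equation}
with $C_0$ a large constant. In particular $\kappa k\le\Gamma\le CnkL^2$.

\begin{theorem}\label{thm:par}
If $m\ge C(\kappa R+\Gamma L)$, then $\delta_k(\nu_m)\le C(nk)^5e^{-L/20}$.
\end{theorem}

Theorem \ref{thm:main} follows by choosing $L=\lceil C\log(nk/\e)\rceil$ and applying Theorem \ref{thm:comp} to $\nu_{\lfloor m/2\rfloor}$ and $\nu_{\lceil m/2\rceil}$.

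Before proving Theorem \ref{thm:par} we state its two inputs. Fix $p,q\ge0$ with $r=p+q\le k$, and let $U$ act as $U^{\otimes p}\otimes\bar U^{\otimes q}\otimes1$ on $\cH\otimes K$, where $\cH=(\bbC^{2^n})^{\otimes r}$. We call the $r$ factors of $\cH$ \emph{copies}. Grouping the qubits by site, we also have $\cH=\bigotimes_{x\in\Lambda}\cH_x$ with $\cH_x=(\bbC^2)^{\otimes r}$, and we write $\cH_A=\bigotimes_{x\in A}\cH_x$.

Let $E_B$ be the twirl over all the unitaries of the qubits in $B\subset\Lambda$, acting in this representation. Let $\Phi$ be the channel obtained by averaging over one step of the circuit. For a positive operator $\rho$ on $\cH\otimes K$ we denote by $\rho_A$ its marginal on $\cH_A\otimes K$, so that the reference $K$ is never traced out. We define
\[
H_A(\rho)=\tr\rho_A\log\big(\dim(\cH_A\otimes K)\,\rho_A\big),\qquad H=H_\Lambda .
\]

The computational basis of $\cH_W$ is indexed by the $r$-tuples $z=(z^1,\dots,z^r)$ of strings $z^a\in\{0,1\}^W$, one for each copy.

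\begin{definition}\label{def:bad}
\begin{enumerate}[(a)]
\item For $|W|=L$, we call $z$ \emph{bad} if two of its $r$ strings differ at fewer than $L/10$ sites. Let $\Pi_W$ be the projection on the span of the bad $z$, and let $\beta(\rho)=\max_{|W|=L}\tr(\rho\Pi_W)$. If $n<L$ we put $\beta(\rho)=0$.
\item A vector of $\cH\otimes K$ is \emph{traceless} if, for all $a\le p<b$, it is annihilated by the projection of the copies $a,b$ on $\Omega^{\otimes n}$.
\item A unit vector of $\cH\otimes K$ is \emph{flat} if its marginal on $K$ is $\tau_K$.
\end{enumerate}
\end{definition}

Being traceless corresponds to having at least one infection. Not being bad corresponds to having many infections in the window $W$.

\begin{proposition}[Persistence]\label{prop:pers}
If $\xi$ is a traceless unit vector and $m\ge C\kappa(R+L)$, then $\beta\big(\Phi^m(\kb\xi\xi)\big)\le k^2e^{-L/10}$.
\end{proposition}

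\begin{proposition}[Restricted entropy inequality]\label{prop:ent}
For every positive operator $\rho$ on $\cH\otimes K$,
\[
H(\rho)-H_\emptyset(\rho)\le\Gamma\big(H(\rho)-H(\Phi\rho)\big)+2kL\tr\rho+2kn\beta(\rho).
\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm:par}}
There are three steps. We first reduce to flat traceless inputs. We then use the two propositions to bring the density from $e^{Cnk}$ down to $e^{CkL}$, apart from a small mass. Finally we apply the spectral gap.

\smallskip
\emph{Step 1}. By Schur orthogonality, an irreducible representation of degree at most $k$ occurs in some $U^{\otimes p}\otimes\bar U^{\otimes q}$ with $p+q\le k$. The traceless vectors of the latter form an invariant subspace $\cH^0_{p,q}$, whose orthogonal complement is spanned by copies of $U^{\otimes(p-1)}\otimes\bar U^{\otimes(q-1)}$. By induction, every representation of degree at most $k$ embeds in $\bigoplus_{p+q\le k}\cH^0_{p,q}\otimes K$ for some $K$.

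Let $\xi$ be a unit vector of this sum. Let $\sum_{i\le J}s_i\,u_i\otimes v_i$ be the Schmidt decomposition of one of its components, with $s_1\ge\dots\ge s_J>s_{J+1}=0$ and $J\le2^{nk}$. This component equals
\[
\sum_{j\le J}(s_j-s_{j+1})\sqrt j\;\xi^{(j)},\qquad \xi^{(j)}=j^{-1/2}\sum_{i\le j}u_i\otimes v_i .
\]
Each $\xi^{(j)}$ is traceless, and it is flat once $K$ is replaced by the span of $v_1,\dots,v_j$. The coefficients are nonnegative and add up to
\[
\sum_js_j(\sqrt j-\sqrt{j-1})\le\sum_j\frac{s_j}{\sqrt j}\le\Big((1+nk)\sum_js_j^2\Big)^{1/2}.
\]
There are at most $(k+1)^2$ components. Hence $\xi$ is a combination of flat traceless vectors with total weight at most $(k+1)\sqrt{1+nk}$, and
\begin{equation}\label{eq:flat}
\delta_k(\nu_m)\le(k+1)^2(1+nk)\,\sup\Big\|\int V_1(U)\kb{\xi_1}{\xi_2}V_2(U)^*\,(\nu_m-\pi)(dU)\Big\|_1 .
\end{equation}
Here $V_i=U^{\otimes p_i}\otimes\bar U^{\otimes q_i}\otimes1_{K_i}$ with $p_i+q_i\le k$, and $\xi_i$ is a flat traceless vector in the space of $V_i$.

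\smallskip
\emph{Step 2}. Let $\xi\in\cH\otimes K$ be flat and traceless. Write $\rho_m=\Phi^m(\kb\xi\xi)$ and $N=\dim(\cH\otimes K)\le4^{nk}$. Let $m_0=\lceil C\kappa(R+L)\rceil$ be as in Proposition \ref{prop:pers}, and let $m_1=m_0+\lceil2\Gamma L\rce)$.

\begin{claim}\label{cl:trunc}
There are $M\le e^{CkL}$ and $\alpha\le Cnk^3e^{-L/10}$, not depending on $\xi,p,q$, such that the eigenvalues of $\rho_{m_1}$ larger than $M/N$ add up to at most $\alpha$.
\end{claim}
\begin{proof}[Proof of the claim]
For $b\ge0$ let $\chi(b)$ be obtained from $b$ by setting to zero the eigenvalues not exceeding $e^{6kL}/N$. Define $b_0=\chi(\rho_{m_0})$ and $b_{j+1}=\chi(\Phi b_j)$. Since $\Phi$ is positive and unital, by induction
\begin{equation}\label{eq:split}
0\le\rho_{m_0+j}-b_j\le(j+1)e^{6kL}/N .
\end{equation}
In particular $\beta(b_j)\le k^2e^{-L/10}$. Moreover the marginal of $b_j$ on $K$ is at most $\tau_K$, so that $H_\emptyset(b_j)\le0$.

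Let $G(b)=H(b)+L\tr b$. By construction $G(b_j)\ge6kL\tr b_j$, and Proposition \ref{prop:ent} gives
\[
G(b_j)\le\Gamma\big(G(b_j)-G(\Phi b_j)\big)+3kL\tr b_j+2nk^3e^{-L/10}.
\]
The middle term on the right is at most $G(b_j)/2$.

Next, $G(b)$ is the mean of the $N$ numbers $y(\log y+L)$, where $y$ runs over the eigenvalues of $Nb$. As $y(\log y+L)\ge-e^{-L}$ for $y\ge0$, we have $G(\chi(b))\le G(b)+e^{-L}$. Altogether
\[
G(b_{j+1})\le\Big(1-\frac1{2\Gamma}\Big)G(b_j)+\frac{2nk^3}{\Gamma}e^{-L/10}+e^{-L}.
\]
Since $G(b_0)\le2nk+L$, for $j=\lceil2\Gamma L\rceil$ we obtain
\[
\tr b_j\le G(b_j)\le(2nk+L)e^{-L}+4nk^3e^{-L/10}+2\Gamma e^{-L}\le Cnk^3e^{-L/10}.
\]

Take $M=2(j+1)e^{6kL}$, and let $\Pi$ be the spectral projection of $\rho_{m_1}$ on the eigenvalues larger than $M/N$. By \eqref{eq:split},
\[
\tr(\Pi\rho_{m_1})\le\tr b_j+\frac{M}{2N}\tr\Pi\le\tr b_j+\frac12\tr(\Pi\rho_{m_1}),
\]
which proves the claim.
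\end{proof}

\emph{Step 3}. Let $\xi_1,\xi_2$ be as in \eqref{eq:flat}, and let $N_1,N_2$ be the dimensions of their spaces. Put $w_i=V_i(U)\xi_i$ with $U\sim\nu_{m_1}$, and $X=\bbE\kb{w_1}{w_2}$. Let $S_i$ be the spectral projection of $\bbE\kb{w_i}{w_i}$ on $[0,M/N_i]$, and let $X'=S_1XS_2$. Claim \ref{cl:trunc} and the Cauchy--Schwarz inequality give
\[
\|X-X'\|_1\le\bbE\|(1-S_1)w_1\|+\bbE\|(1-S_2)w_2\|\le2\sqrt\alpha,\qquad\|X'\|\le\frac M{\sqrt{N_1N_2}} .
\]

The operator in \eqref{eq:flat} equals $\Theta(X)$, where
\[
\Theta(Y)=\int V_1(U)YV_2(U)^*\,(\nu_{m-m_1}-\pi)(dU).
\]
Clearly $\|\Theta(X-X')\|_1\le4\sqrt\alpha$. The map $Y\mapsto V_1(U)YV_2(U)^*$ is a unitary representation for the Hilbert--Schmidt norm, so Corollary \ref{cor:gap} applies to $\Theta$. All the matrices involved have rank at most $N_*=\min(N_1,N_2)$. Therefore
\[
\|\Theta(X')\|_1\le\sqrt{N_*}\,e^{-c(m-m_1)/\kappa}\|X'\|_2\le N_*e^{-c(m-m_1)/\kappa}\|X'\|\le Me^{-c(m-m_1)/\kappa}.
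\]
This is at most $e^{-L}$ when $m\ge m_1+C\kappa kL$, which holds under the assumption of the theorem. Inserting the two bounds in \eqref{eq:flat} finishes the proof. \qed

\section{Persistence of infections}\label{sec:pers}
The event of being bad involves two copies at a time, so Proposition \ref{prop:pers} is a statement about a classical particle system.

The \emph{infection process} $\eta_m\subset\Lambda$ uses the same random pairs as the circuit. A gate on $\{x,y\}$ has no effect if neither site is in $\eta$. Otherwise it replaces $\eta\cap\{x,y\}$ by $\{x,y\}$, $\{x\}$ or $\{y\}$, with probabilities $3/5$, $1/5$ and $1/5$. This is the Pauli support chain of \cite{HL,BF}. It is also an instance of the coalescing and branching exclusion process of \cite{HMT}. As is done in \cite[Section 5]{MST} for the biased annihilating branching process, we estimate an exponential moment of the number of infections by duality. Here the dual is the biased voter model (see e.g.\ \cite{BG}).

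\begin{lemma}\label{lem:inf}
For all $\eta_0\ne\emptyset$ and all $W\subset\Lambda$,
\[
\bbE\big[(2/3)^{|\eta_m\cap W|}\big]\le(3/4)^{|W|}+e^{CR-cm/\kappa}.
\]
\end{lemma}
\begin{proof}
Identify sets with their indicators. The three outcomes of a gate send $(\eta_x,\eta_y)$ to $(u,u)$, $(u,0)$ and $(0,u)$, where $u=\eta_x\vee\eta_y$. Define the corresponding dual maps by giving to both $\zeta_x$ and $\zeta_y$ the value $\zeta_x\vee\zeta_y$, $\zeta_x$ and $\zeta_y$ respectively. In each case the image of $\eta$ meets $\zeta$ if and only if $\eta$ meets the image of $\zeta$.

Let $\zeta_m$ be the chain driven by the dual maps, started from a set $\zeta_0$ which contains each site of $W$ independently with probability $1/3$. The steps being i.i.d., we may reverse their order, and so
\[
\bbE\big[(2/3)^{|\eta_m\cap W|}\big]=\bbP(\eta_m\cap\zeta_0=\emptyset)=\bbP(\eta_0\cap\zeta_m=\emptyset)\le\bbP(\zeta_m\ne\Lambda).
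\]

Call a gate \emph{discordant} if exactly one of its sites is in $\zeta$. Only such gates change $\zeta$. They increase $|\zeta|$ by one with probability $4/5$ and decrease it by one otherwise. Thus $4^{-|\zeta_m|}$ is a martingale and
\[
\bbP(\zeta_m=\emptyset)\le\bbE\,4^{-|\zeta_0|}=(3/4)^{|W|}.
\]

It remains to bound $\bbP(0<|\zeta_m|<n)$. Let $\theta=1$ for the all-to-all circuits and $\theta=1-1/d$ for the lattice circuit. Set
\[
w(0)=0,\qquad w(j)=\min(j,n-j)^{-\theta}\quad(0<j<n),\qquad\psi(j)=\exp\Big(\frac1{10}\sum_{i=j}^{n-1}w(i)\Big).
\]
Then $1\le\psi\le e^{CR}$ and $w(j-1)\le2w(j)$ for $0<j<n$. We have $\frac45e^{-y}+\frac15e^{2y}\le1-y/4$ for $0\le y\le1/10$. Hence a discordant gate applied when $|\zeta|=j$ multiplies $\psi(|\zeta|)$, on average, by at most $1-w(j)/40$.

Consider a step starting from $0<|\zeta|<n$, and put $\mu=\min(|\zeta|,n-|\zeta|)$. In the sequential circuit the gate is discordant with probability at least $\mu/n$. In the lattice circuit this probability is at least $c\mu^\theta/n$, because by the isoperimetric inequality in a box \cite{BL} at least $c\mu^{1-1/d}$ edges leave $\zeta$.

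In the parallel circuit the number $Y$ of discordant gates satisfies $Y\le\mu$ and $\bbE Y\ge\mu/2$. If we apply these gates one at a time, $\min(|\zeta|,n-|\zeta|)$ never exceeds $2\mu$. The whole step therefore multiplies $\psi$, on average, by at most
\[
\bbE\Big(1-\frac1{80\mu}\Big)^Y\le1-\frac{\bbE Y}{160\mu}\le1-\frac1{320}.
\]

In all three cases the factor is at most $1-c/\kappa$. As $\emptyset$ and $\Lambda$ are absorbing,
\[
\bbP(0<|\zeta_m|<n)\le\bbE\big[\psi(|\zeta_m|);\,0<|\zeta_m|<n\big]\le e^{CR-cm/\kappa}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:pers}}
Fix $W$ with $|W|=L$ and two copies $a<b$. Measure $\Phi^m(\kb\xi\xi)$ in the computational basis, and let $\Delta$ be the number of sites of $W$ at which $z^a$ and $z^b$ differ. By a union bound it suffices to prove that $\bbP(\Delta<L/10)\le2e^{-L/10}$.

Let $\mathcal T$ be the event that every site has met a gate. Its complement has probability at most $ne^{-cm/\kappa}$. Condition on a choice of the positions of the gates for which $\mathcal T$ holds, and let $\sigma$ be the resulting state of the copies $a,b$. The last gate at $x$ absorbs any one-qubit unitary at $x$, so $\sigma$ is invariant under all the twirls $E_{\{x\}}$. Let $I_x=\kb{00}{00}+\kb{11}{11}$ act on the two qubits of the copies $a,b$ at $x$. Then
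\begin{equation}\label{eq:mgf}
\bbE[2^{-\Delta}\mid\text{positions}]=\tr\Big(\sigma\bigotimes_{x\in W}\frac{1+E_{\{x\}}(I_x)}2\Big).
\end{equation}

Suppose first that both copies carry $U$, or that both carry $\bar U$. The range of $I_x$ lies in the symmetric subspace, which is irreducible of dimension $3$. By Schur's lemma $E_{\{x\}}(I_x)\le2/3$, and \eqref{eq:mgf} is at most $(5/6)^L$.

Suppose next that $a\le p<b$, and let $O_x=\kb\Omega\Omega$ at $x$. For $g\in\U(j)$, the representation $g\otimes\bar g$ is the sum of the trivial one, on the maximally entangled vector, and of an irreducible one of dimension $j^2-1$. With $j=2$ this gives $E_{\{x\}}(I_x)=O_x+\frac13(1-O_x)$. Hence \eqref{eq:mgf} equals
\[
\sum_{\eta\subset\Lambda}(2/3)^{|\eta\cap W|}\tr(\sigma O_\eta),\qquad O_\eta=\bigotimes_{x\in\eta}(1-O_x)\bigotimes_{x\notin\eta}O_x .
\]
With $j=4$ we see that $E_{\{x,y\}}$ fixes $O_xO_y$, and that it maps $(1-O_x)(1-O_y)$, $(1-O_x)O_y$ and $O_x(1-O_y)$ to $\frac9{15}$, $\frac3{15}$ and $\frac3{15}$ times $1-O_xO_y$. Thus $\eta\mapsto\tr(\sigma O_\eta)$ is the conditional law of $\eta_m$ given the positions. Its initial law gives no mass to $\emptyset$, because $\xi$ is traceless.

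In both cases, averaging over the positions and using Lemma \ref{lem:inf} and Markov's inequality, we find
\[
\bbP(\Delta<L/10)\le ne^{-cm/\kappa}+2^{L/10}\big((5/6)^L+e^{CR-cm/\kappa}\big).
\]
Since $2^{1/10}\cdot\frac56\le e^{-1/10}$ and $\log n\le CR$, this is at most $2e^{-L/10}$ for $m\ge C\kappa(R+L)$. \qed

\section{The restricted entropy inequality}\label{sec:ent}
We prove Proposition \ref{prop:ent} by removing the sites one at a time. The sites already removed are measured, and the outcomes serve as a kinetic constraint which allows us to refresh the next site. This is the analogue of using the infection to the left of a block in \cite[Section 4]{MST}.

By homogeneity and continuity we may assume that $\rho$ is a state of full rank. For $B\subset A$ let
\[
\cD^A_B(\rho)=D(\rho_A\|E_B\rho_A)=H_A(\rho)-H_A(E_B\rho).
\]
Since $E_B$ commutes with partial traces outside $B$, this quantity is non-decreasing in $A$. For $x\notin A$ we have, by \eqref{eq:cond},
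\begin{equation}\label{eq:incr}
H_{A\cup\{x\}}(\rho)-H_A(\rho)=D(\rho_{A\cup\{x\}}\|\tau_{\cH_x}\otimes\rho_A)\le2k .
\end{equation}

We need two lemmas. For the first one let $A,W,\{x\}$ be disjoint, and let $A'$ be their union. For a basis vector $z$ of $\cH_W$ let $\rho^z=\langle z|\rho_{A'}|z\rangle$, a positive operator on $\cH_{A\cup\{x\}}\otimes K$. Put
\[
h(z)=D(\rho^z\|\tau_{\cH_x}\otimes\rho^z_A).
\]
By joint convexity and \eqref{eq:cond},
\begin{equation}\label{eq:hz}
H_{A\cup\{x\}}(\rho)-H_A(\rho)\le\sum_zh(z),\qquad0\le h(z)\le2k\tr\rho^z .
\end{equation}
For $B\subset W$, the \emph{constraint} $c_B(z)$ equals one if the restrictions of $z^1,\dots,z^r$ to $B$ are pairwise distinct, and zero otherwise.

\begin{lemma}\label{lem:fac}
$\sum_zc_B(z)h(z)\le\cD^{A'}_{B\cup\{x\}}(\rho)$.
\end{lemma}

That distinct control strings decouple the copies is a familiar device for reversible circuits \cite{BHo,GHP} and for constructions of designs \cite{MPSY}. The second lemma turns the spectral gap of a small block into an entropy inequality. Its method is due to Gao, Junge, LaRacuente and Li \cite{GJLL}, and it was applied to circuits in \cite{LaR}. We include a proof for completeness.

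\begin{lemma}\label{lem:block}
Let $B=\{y_0,\dots,y_s\}\subset A$, with $s\ge1$ and the $y_i$ distinct. Then
\[
\cD^A_B(\rho)\le Cks\sum_{i=1}^s\cD^A_{\{y_{i-1},y_i\}}(\rho).
\]
\end{lemma}

\subsection{Proof of Proposition \ref{prop:ent}}
If $n\le L$ the result follows from \eqref{eq:incr}, so we assume that $n>L$. Given an ordering $x_1,\dots,x_n$ of $\Lambda$, let $A_j=\{x_j,\dots,x_n\}$ and $e_j=\{x_j,x_{j+1}\}$. For $j>L$ let also $W_j=\{x_{j-L},\dots,x_{j-1}\}$. By \eqref{eq:incr},
\begin{equation}\label{eq:chain}
H(\rho)-H_\emptyset(\rho)\le2kL+\sum_{j>L}\big(H_{A_j}(\rho)-H_{A_{j+1}}(\rho)\big).
\end{equation}
We bound the $j$-th term by \eqref{eq:hz}, with $A=A_{j+1}$, $W=W_j$ and $x=x_j$, so that $A'=A_{j-L}$. The bad $z$ contribute at most $2k\beta(\rho)$.

\subsubsection{The lattice circuit}
We order $\Lambda$ along a Hamiltonian path. If $z$ is not bad then $c_{W_j}(z)=1$. The two lemmas give
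\[
H_{A_j}(\rho)-H_{A_{j+1}}(\rho)\le2k\beta(\rho)+CkL\sum_{i=j-L}^{j-1}\cD^\Lambda_{e_i}(\rho).
\]
Each edge appears for at most $L$ values of $j$. The box has at most $dn$ edges and $H$ is convex, so
\[
\sum_{i<n}\cD^\Lambda_{e_i}(\rho)\le dn\big(H(\rho)-H(\Phi\rho)\big).
\]
Together with \eqref{eq:chain}, this proves the proposition with $\Gamma$ as in \eqref{eq:Gamma}.

\subsubsection{The all-to-all circuits}
Here we avoid the factor $L^2$ by using a small random part of the window. Let $s=\lceil20\log(2k)\rceil\le L$, and let $B$ be a uniformly random subset of $W_j$ of size $s$. If $z$ is not bad, then
\[
\bbP\big(c_B(z)=0\big)\le\tfrac12k^2(9/10)^s\le\tfrac12 .
\]
By Lemma \ref{lem:fac},
\begin{equation}\label{eq:mf}
H_{A_j}(\rho)-H_{A_{j+1}}(\rho)\le2k\beta(\rho)+2\,\bbE_B\,\cD^{A_{j-L}}_{B\cup\{x_j\}}(\rho).
\end{equation}

We now take the ordering uniformly at random and set $a_i=\bbE\,\cD^{A_i}_{e_i}(\rho)$ for $i<n$. By exchangeability, $a_i$ does not change if $e_i$ is replaced by $\{x_u,x_v\}$ for any fixed $i\le u<v\le n$. The choice $(u,v)=(n-1,n)$ shows that $a_i$ is non-increasing in $i$.

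Apply Lemma \ref{lem:block} to $B\cup\{x_j\}$, listed by increasing index. The mean of the last term of \eqref{eq:mf} is then at most $Cks^2a_{j-L}$. Therefore \eqref{eq:chain} gives
\[
H(\rho)-H_\emptyset(\rho)\le2kL+2kn\beta(\rho)+Cks^2\sum_{i<n}a_i ,
\]
and it only remains to check that
\begin{equation}\label{eq:diss}
\sum_{i<n}a_i\le2\kappa\big(H(\rho)-H(\Phi\rho)\big).
\end{equation}

For the sequential circuit, convexity of $H$ gives $H(\rho)-H(\Phi\rho)\ge a_1$, and \eqref{eq:diss} follows. For the parallel circuit, $e_1,e_3,\dots,e_{n-1}$ is a uniform perfect matching. Telescoping,
\[
H(\rho)-H(E_{e_{n-1}}\cdots E_{e_3}E_{e_1}\rho)=\sum_{i\text{ odd}}\cD^\Lambda_{e_i}(E_{e_{i-2}}\cdots E_{e_1}\rho)\ge\sum_{i\text{ odd}}\cD^{A_i}_{e_i}(\rho),
\]
because the earlier gates do not affect the marginal on $A_i$. Averaging and using convexity again, we get $H(\rho)-H(\Phi\rho)\ge\sum_{i\text{ odd}}a_i\ge\frac12\sum_{i<n}a_i$. \qed

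\subsection{Proof of Lemma \ref{lem:fac}}
Among the unitaries of the qubits $B\cup\{x\}$ consider the subgroup of controlled ones,
\[
\sum_{y\in\{0,1\}^B}\kb yy\otimes g_y,\qquad g_y\in\U(2),
\]
and let $E$ be the twirl over this subgroup. Since $EE_{B\cup\{x\}}=E_{B\cup\{x\}}$, identity \eqref{eq:pyth} gives
\[
\cD^{A'}_{B\cup\{x\}}(\rho)\ge D(\rho_{A'}\|E\rho_{A'}).
\]

The subgroup acts block diagonally with respect to the basis of $\cH_W$. In the block $z$ it applies to the $a$-th qubit of $\cH_x$ the matrix $g_y$, or its conjugate if $a>p$, where $y$ is the restriction of $z^a$ to $B$. Call $E^z$ the corresponding twirl on $\cH_x$. Measuring $\cH_W$ is a channel, so
\[
D(\rho_{A'}\|E\rho_{A'})\ge\sum_zD(\rho^z\|E^z\rho^z).
\]
If $c_B(z)=1$, the $r$ qubits of $\cH_x$ receive independent Haar unitaries. Then $E^z\rho^z=\tau_{\cH_x}\otimes\rho^z_A$ and the term equals $h(z)$. The other terms are nonnegative. \qed

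\subsection{Proof of Lemma \ref{lem:block}}
Write $\rho$ for $\rho_A$, and let $N=\dim\cH_B\le2^{k(s+1)}$. Let $\Psi$ be the channel which applies the twirls $E_{\{y_{i-1},y_i\}}$ with $i$ odd, then those with $i$ even, and repeats this $u$ times. By Theorem \ref{thm:BH} for the qubits of $B$, we can choose $u\le Cks$ so that $\Psi-E_B$ has norm at most $1/(4N^2)$ on the matrices on $\cH_B$, equipped with $\|\cdot\|_2$.

For any twirl $E$, \eqref{eq:pyth} and monotonicity give $D(\rho\|E\sigma)\le D(\rho\|E\rho)+D(\rho\|\sigma)$. Iterating,
\[
D(\rho\|\Psi\rho)\le u\sum_{i=1}^s\cD^A_{\{y_{i-1},y_i\}}(\rho).
\]
It is therefore enough to show that $D(\rho\|E_B\rho)\le8D(\rho\|\Psi\rho)$.

\begin{claim}
Let $\Psi'=4\Psi-3E_B$. Both $\Psi'$ and $2E_B-\Psi'$ are completely positive.
\end{claim}
\begin{proof}[Proof of the claim]
We argue as in \cite{BHH}. Let $V$ be the representation on $\cH_B$ of the unitary group of the qubits of $B$. The Choi matrices $J(\Psi)$ and $J(E_B)$ are the quadratic forms $X\mapsto\bbE|\tr X^*V(g)|^2$ for two laws of $g$, the second being the Haar measure. Both are supported on the linear span of the matrices $V(g)$.

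By Schur orthogonality, the eigenvalues of $J(E_B)$ on this span are the ratios of multiplicity to dimension of the irreducible components of $V$. Hence they are at least $1/N$. On the other hand, $J(\Psi)-J(E_B)$ has the same entries as the $N^2\times N^2$ matrix of $\Psi-E_B$, so its Hilbert--Schmidt norm is at most $1/(4N)$. Thus $\pm(J(\Psi)-J(E_B))\le\frac14J(E_B)$, as required.
\end{proof}

Set $\sigma=E_B\rho$, $\omega=\Psi\rho$ and $\omega'=\Psi'\rho$. By the claim $\omega,\omega'\le2\sigma$. Moreover $\Psi'$ is a channel which fixes $\sigma$, so $D(\omega'\|\sigma)\le D(\rho\|\sigma)$.

For Hermitian $X$ and positive definite $S$ let
\[
|X|_S^2=\int_0^\infty\tr\big(X(S+v)^{-1}X(S+v)^{-1}\big)\,dv .
\]
This is a positive quadratic form in $X$. As a function of $S$ it is non-increasing and homogeneous of degree $-1$. For states $S,S'$ with $S'$ of full rank, Taylor's formula applied to $t\mapsto D(tS+(1-t)S'\|S')$ reads
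\[
D(S\|S')=\int_0^1(1-t)\,|S-S'|^2_{tS+(1-t)S'}\,dt .
\]
Since $t\omega'+(1-t)\sigma\le2\sigma$, this gives $|\omega'-\sigma|^2_\sigma\le4D(\omega'\|\sigma)\le4D(\rho\|\sigma)$.

Finally, $t\rho+(1-t)\sigma$ dominates both $\frac12(t\rho+(1-t)\omega)$ and $(1-t)\sigma$. Writing $\rho-\sigma=(\rho-\omega)+\frac14(\omega'-\sigma)$, we obtain
\[
D(\rho\|\sigma)\le4D(\rho\|\omega)+\tfrac18|\omega'-\sigma|_\sigma^2\le4D(\rho\|\omega)+\tfrac12D(\rho\|\sigma).
\]
This proves the lemma and completes the proof of Theorem \ref{thm:main}. \qed

\begin{remark}
The random choice of the pairs enters Proposition \ref{prop:ent} through the fact that a single step dissipates entropy along every edge. Our proof does not cover circuits with a deterministic arrangement of the gates. We also do not claim that the dependence on $k$ in Theorem \ref{thm:main} is optimal.
\end{remark}

\begin{thebibliography}{99}
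\bibitem{BH} T. Baer and J. Haah. Random unitary circuits with constant spectral gap. arXiv:2607.20919, 2026.
\bibitem{BCRT} O. Blondel, N. Cancrini, F. Martinelli, C. Roberto and C. Toninelli. Fredrickson--Andersen one spin facilitated model out of equilibrium. \emph{Markov Process. Related Fields} 19, 2013.
\bibitem{BL} B. Bollob\'as and I. Leader. Edge-isoperimetric inequalities in the grid. \emph{Combinatorica} 11, 1991.
\bibitem{BG} M. Bramson and D. Griffeath. On the Williams--Bjerknes tumour growth model I. \emph{Ann. Probab.} 9, 1981.
\bibitem{BHH} F. Brand\~ao, A. Harrow and M. Horodecki. Local random quantum circuits are approximate polynomial-designs. \emph{Comm. Math. Phys.} 346, 2016.
\bibitem{BHo} A. Brodsky and S. Hoory. Simple permutations mix even better. \emph{Random Structures Algorithms} 32, 2008.
\bibitem{BF} W. Brown and O. Fawzi. Decoupling with random quantum circuits. \emph{Comm. Math. Phys.} 340, 2015.
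\bibitem{CHHLMT} C.-F. Chen, J. Haah, J. Haferkamp, Y. Liu, T. Metger and X. Tan. Incompressibility and spectral gaps of random circuits. \emph{FOCS} 2025; arXiv:2406.07478.
\bibitem{FGHD} M. Folkertsma, L. Grevink, J. Helsen and A. Dutkiewicz. Arts \& crafts: Strong random unitaries and geometric locality. arXiv:2605.03023, 2026.
\bibitem{GJLL} L. Gao, M. Junge, N. LaRacuente and H. Li. Complete positivity order and relative entropy decay. \emph{Forum Math. Sigma} 13, 2025.
\bibitem{GHP} L. Gretta, W. He and A. Pelecanos. More efficient approximate $k$-wise independent permutations from random reversible circuits via log-Sobolev inequalities. \emph{SODA} 2025.
\bibitem{HL} A. Harrow and R. Low. Random quantum circuits are approximate 2-designs. \emph{Comm. Math. Phys.} 291, 2009.
\bibitem{HMT} I. Hartarsky, F. Martinelli and C. Toninelli. Coalescing and branching simple symmetric exclusion process. \emph{Ann. Appl. Probab.} 32, 2022.
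\bibitem{HP} P. Hayden and J. Preskill. Black holes as mirrors: quantum information in random subsystems. \emph{J. High Energy Phys.} 09:120, 2007.
\bibitem{KSW} D. Kretschmann, D. Schlingemann and R. Werner. A continuity theorem for Stinespring's dilation. \emph{J. Funct. Anal.} 255, 2008.
\bibitem{LaR} N. LaRacuente. Quantum relative entropy decay composition yields shallow, unstructured $k$-designs. arXiv preprint, 2025.
\bibitem{LL} N. LaRacuente and F. Leditzky. Approximate unitary $k$-designs from shallow, low-communication circuits. \emph{Comm. Math. Phys.} 407, 2026.
\bibitem{MH} F. Ma and H.-Y. Huang. How to construct random unitaries. \emph{STOC} 2025.
\bibitem{MST} F. Martinelli, A. Shapira and C. Toninelli. Long time behaviour of one facilitated kinetically constrained models: results and open problems. arXiv preprint, October 2025.
\bibitem{MP} U. Maurer and K. Pietrzak. Composition of random systems: when two weak make one strong. \emph{TCC} 2004.
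\bibitem{MPSY} T. Metger, A. Poremba, M. Sinha and H. Yuen. Simple constructions of linear-depth $t$-designs and pseudorandom unitaries. \emph{FOCS} 2024.
\bibitem{PBOM} T. Parella-Dilm\'e, J. Barber\`a-Rodr\'iguez, S. F. E. Oliviero and A. A. Mele. Strong unitary designs in optimal depth and space. arXiv:2608.13491, 2026.
\bibitem{SHH} T. Schuster, J. Haferkamp and H.-Y. Huang. Random unitaries in extremely low depth. \emph{Science} 389, 2025.
\bibitem{SMLBH} T. Schuster, F. Ma, A. Lombardi, F. Brand\~ao and H.-Y. Huang. Strong random unitaries and fast scrambling. arXiv:2509.26310, 2025.
\bibitem{SS} Y. Sekino and L. Susskind. Fast scramblers. \emph{J. High Energy Phys.} 10:065, 2008.
\bibitem{Wat} J. Watrous. \emph{The Theory of Quantum Information}. Cambridge University Press, 2018.
\end{thebibliography}

\end{document}
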